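\documentclass[12pt,leqno,oneside]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,parskip}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\newcommand\Z{{\mathbb Z}}
\newcommand\F{{\mathbb F}}
\newcommand\Q{{\mathbb Q}}
\newcommand\CC{{\mathbb C}}
\newcommand\cP{{\mathcal P}}
\newcommand\cU{{\mathcal U}}
\newcommand\Perf{\mathrm{Perf}}
\newcommand\HFhat{\widehat{HF}}
\newcommand\Is{I^{\#}}

\begin{document}
\title{Surgery Triangles Determine Instanton Homology Away From Two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Framed instanton homology $\Is$ and Heegaard Floer homology $\HFhat$ come from unrelated equations, but they respond to Dehn surgery in the same way: three fillings of a knot complement, along slopes at pairwise distance one, fit into an exact triangle. Baldwin and Bloom showed that finitely many handlebodies generate all $3$-manifolds with a given boundary under such triangles, and Culler computed the resulting Grothendieck group (see \cite{Cu} for both results). One would like to conclude that the triangles determine the Floer groups. The obstacle is that the third term of an exact triangle depends on the map between the other two.

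In this paper we remove that obstacle after inverting $2$. Write $\Is(Y,\omega)$ for framed instanton homology with the $SO(3)$ bundle dual to a mod $2$ cycle $\omega$.

\begin{theorem}\label{main}
For every rational homology sphere $Y$ and every $\omega$, there is an isomorphism of abelian groups
\[ \Is(Y,\omega;\Z[\tfrac12]) \cong \HFhat(Y;\Z[\tfrac12]). \]
\end{theorem}

\begin{corollary}
On rational homology spheres the two theories have the same odd torsion, and the same dimension over every field of characteristic other than $2$. If $\HFhat(Y;\Z)$ is free, then all torsion in $\Is(Y,\omega;\Z)$ is $2$-primary.
\end{corollary}

The ring cannot be improved. For the Poincar\'e sphere, $\HFhat\cong\Z$, while $\Is$ has $2$-torsion \cite{Bh}.

Kronheimer and Mrowka \cite{KM2} conjectured that the sutured versions of the two theories agree over $\CC$. That conjecture is the subject of two recent preprints, which give a spectral sequence \cite{BLSY} and an isomorphism \cite{Iso}. We use neither. Sutured instanton homology is defined by taking generalized eigenspaces over $\CC$ (see \cite{TY}), so it does not see torsion, and the relevant eigenvalues collide modulo any given prime once the genus is large. For the dimensions of $\Is$ of knot surgeries over other fields, see \cite{LY3}.

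We deduce Theorem \ref{main} from a uniqueness theorem. A \emph{surgery theory of genus $g$} assigns modules to closed $3$-manifolds containing a nonseparating surface $\Sigma_g$. It has surgery cubes, it vanishes when $\Sigma_g$ compresses, and it satisfies the adjunction inequality. Its value on $S^1\times\Sigma_g$ is its \emph{coefficient module}. The precise definition is in Section 4. For an abelian group $V$ and a module $A$, write $V*A=(V\otimes A)\oplus\mathrm{Tor}(V,A)$.

\begin{theorem}\label{unique}
Let $M$ be a balanced sutured manifold with $H_2(M)=0$. There is a number $g_0$ with the following property. If $G$ is a surgery theory of genus $g\geq g_0$ over a principal ideal domain, with coefficient module $A$, then the value of $G$ on any genus $g$ closure of $M$ is $SHM(M;\Z)*A$.
\end{theorem}

Here $SHM$ is sutured monopole homology. No excision theorem or $\mathrm{spin}^c$ decomposition is assumed.

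The main point is a stronger form of generation. Modulo manifolds in which $\Sigma_g$ compresses, a sutured handlebody is a \emph{direct sum} of products, each tensored with a complex of abelian groups, and this follows from the surgery triangles alone. We prove the algebraic form of this statement in Sections 2 and 3, and deduce Theorem \ref{unique} in Sections 4 and 5. In Section 6 we build a surgery theory from $\Is$ by inverting the map induced by a Lefschetz fibration. This map has a power of $2$ as an eigenvalue, up to sign, so the localization is nonzero at every odd prime.

Several ingredients are borrowed. Baldwin and Sivek \cite{BS} realized bypass triangles as surgery triangles. Drilling an arc and twisting the sutures many times is a technique of Li and Ye \cite{LY1}; see also \cite{BLY}. Our categories are relatives of the contact categories of Honda and Tian \cite{HT} and Cooper \cite{Co}, and we analyze them using D.~Thurston's theorem on triple diagrams \cite{Th}. The surgery cubes over $\Z$ are due to Scaduto \cite{Sc} and to Qiu and Ye \cite{QY}.

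All isomorphisms of Floer groups below are abstract and ungraded. We make no claim about naturality, or about $\Is(Y)$ when $b_1(Y)>0$.

\section{Diagrams}

By a category we mean a pretriangulated dg category over $\Z$, and by a quotient we mean a Verdier quotient. Morphisms, including isomorphisms, may be homogeneous of any degree.

Let $\cP$ be the category freely generated by one arrow $x_1\to x_\infty$, that is, the category of perfect complexes over the quiver $A_2$. If $x_0$ is the cone, then there is a triangle
\[ x_\infty\to x_0\to x_1\to x_\infty, \]
and any one of its three arrows generates $\cP$ freely. For a finite set $L$, an exact functor out of $\cP^{\otimes L}$ is the same thing as a coherently commutative cube with directions indexed by $L$. A \emph{state} $s\in\{0,1,\infty\}^L$ gives an object $\bigotimes_i x_{s(i)}$, which we also call $s$.

\begin{definition}
A \emph{diagram} on an oriented surface is a properly embedded graph whose interior vertices, called \emph{crossings}, have valence six, and whose complementary regions are colored black and white in checkerboard fashion. Circles without vertices are allowed. A \emph{smoothing} replaces a crossing by three parallel strands.
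\end{definition}

Each crossing has three smoothings, which are permuted by rotation. We label them $\infty,0,1$ in the cyclic order given by one sense of rotation, the same for all crossings. (The sense is fixed in Lemma \ref{bypass}.) A state then determines a $1$-manifold, its \emph{tangle}. The Euler characteristic of the black region is the same for all states. A \emph{face} of a diagram is obtained by smoothing some of its crossings.

We will use diagrams in a disk, and diagrams in a rectangle with endpoints on the left and right sides. In a disk, a state is \emph{null} if its tangle contains a circle. In a rectangle, a state is null if its tangle contains a circle or has no strand from left to right.

\begin{definition}
If $\Delta$ is a diagram with set of crossings $L$, then $\cU(\Delta)$ is the quotient of $\cP^{\otimes L}$ by the null states.
\end{definition}

A face $\Delta'$ of $\Delta$ gives a functor $\cU(\Delta')\to\cU(\Delta)$. Placing rectangles side by side gives a functor $\cU(\Delta)\otimes\cU(\Delta')\to\cU(\Delta\Delta')$, since null states remain null.

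\begin{proposition}\label{disk}
Let $\Delta$ be a diagram in a disk with two endpoints, or in a rectangle with two endpoints on each side. If $x$ is a state which is not null, then $V\mapsto V\otimes x$ is an equivalence $\Perf(\Z)\to\cU(\Delta)$.
\end{proposition}

\begin{proof}
We begin with two moves on diagrams in a disk.

Suppose that a crossing bounds an empty monogon. One of its smoothings creates a circle. The quotient of $\cP$ by that object is $\Perf(\Z)$, and the other two smoothings, which give the same tangle, become isomorphic generators. So either of these two faces has the same category as $\Delta$.

Next consider two crossings joined by an empty bigon. They fill a disk with eight endpoints, and the \emph{$2\leftrightarrow2$ move} rotates this disk by a quarter turn. Say the bigon is white, and let $a,b,c,d$ be the black boundary arcs in cyclic order. A smoothing of the first crossing is one of the black bands $ab,ac,bc$, and a smoothing of the second is one of $cd,ac,da$. We choose the labels so that these are the cyclic orders. The only null state is $(ac,ac)$. A commutative square whose last vertex is zero is a span, so the category is freely generated by
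\[ x=(ac,cd)\longleftarrow z=(ab,cd)\longrightarrow y=(ab,ac). \]
Let $x'$ and $y'$ be the cones of these arrows, and let $t$ be their pushout. Record a tangle by the partition it induces on $\{a,b,c,d\}$. Each of the eight remaining states is isomorphic to the object listed under its tangle:
\begin{center}
\begin{tabular}{|c|c|c|c|c|c|}\hline
$ab\,|\,cd$ & $acd\,|\,b$ & $abc\,|\,d$ & $bcd\,|\,a$ & $abd\,|\,c$ & $bc\,|\,da$\\ \hline
$z$ & $x$ & $y$ & $x'$ & $y'$ & $t$\\ \hline
\end{tabular}
\end{center}
The span $y'\leftarrow t\to x'$ also generates freely, because the first span is recovered from it by taking fibers and their pullback. Its cones are $x$ and $y$, and its pushout is $z$. This is exactly the table for the rotated diagram. So the move induces an equivalence which matches states having the same tangle. Tensoring with the other crossings and passing to quotients, the same is true inside any larger diagram.

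We now induct on the number of crossings of $\Delta$. Since $x$ is not null, $\Delta$ is connected. Thurston \cite{Th} proves that a connected diagram in a disk can be reduced to one with the fewest crossings for its pairing of endpoints, using $2\leftrightarrow2$ moves, removals of crossings which bound empty monogons, and removals of empty circles. With two endpoints, the minimal diagram is an arc. So if $\Delta$ has a crossing, some sequence of $2\leftrightarrow2$ moves produces an empty monogon. The two moves above remove a crossing and carry $x$ to a state which is not null, and this completes the induction.

In the case of a rectangle, the Euler characteristic of the black region shows that every state without circles has the same tangle as $x$. Joining the two left endpoints therefore gives a diagram in a disk with the same null states.
\end{proof}

\section{Splitting}

All diagrams in this section lie in rectangles, with an even number of endpoints on each side and with white regions along the top and bottom. A product $\Delta\Delta'$ has $\Delta$ on the left, and $1$ denotes a tangle of parallel strands. A diagram is \emph{pinched} if some arc from the top to the bottom avoids the crossings and meets the diagram transversely in exactly two points. Our goal is the following.

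\begin{proposition}\label{split}
For each even $m\geq2$ there is a diagram $\Omega$, and a state of $\Omega$ whose tangle consists of $m$ parallel strands, such that in $\cU(\Omega)$ this state is a finite direct sum of objects, each of which comes from a pinched face of $\Omega$.
\end{proposition}

Let $\iota_i$ be the tangle with $m$ endpoints on the left and $m-2$ on the right, in which the left endpoints $i$ and $i+1$ are joined. Let $\pi_i$ be its left-right mirror image. Then $\pi_{i\pm1}\iota_i=1$, and $\pi_i\iota_i$ contains a circle. For $1\leq i\leq m-2$, let $\sigma_i$ be the diagram with one crossing on the strands $i,i+1,i+2$. Its smoothings are $1$ and
\[ P_i=\iota_i\pi_{i+1},\qquad Q_i=\iota_{i+1}\pi_i. \]
We number the strands in the direction for which the triangle reads $P_i\to1\to Q_i$. Rotating the rectangle by a half turn preserves this triangle, and replaces $i$ by $m-1-i$.

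A \emph{collar} is a product of diagrams $\sigma_i$. It has a distinguished state $1$. To \emph{enlarge} $\Delta$ is to replace it by $C\Delta C'$, where $C$ and $C'$ are collars. We enlarge the faces of $\Delta$ by the same collars, and we carry objects and morphisms along using the states $1$.

\begin{lemma}\label{nest}
Let $C'$ be a collar on $m-2$ strands, and let $1\leq i\leq m-2$. There is a collar $C$ on $m$ strands with a face $\iota_iC'\pi_{i+1}$, and a morphism $\iota_i1\pi_{i+1}\to1$ in $\cU(C)$ which becomes invertible in $\cU(C\iota_i)$ and in $\cU(\pi_{i+1}C)$.
\end{lemma}

\begin{proof}
After a half turn we may assume that $i$ is odd. Place $C'$ on the strands $3,\dots,m$, and set
\[ C=\sigma_{i-1}\sigma_{i-3}\cdots\sigma_2\;C'\;\sigma_1\sigma_3\cdots\sigma_i. \]
Since $P_1P_3\cdots P_i=\iota_1\pi_{i+1}$ and $Q_{i-1}\cdots Q_2\iota_1=\iota_i$, these smoothings give the required face.

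Starting from the state $1$, make these smoothings one at a time, in the order $P_i$, $Q_{i-1}$, $P_{i-2},\dots,P_1$. Each step after the first is an isomorphism, because the third term of its triangle contains $P_jP_{j+1}$ or $Q_{j+1}Q_j$, and hence a circle. The first step is the morphism $P_i\to1$. Its cone is $Q_i$, and both $Q_i\iota_i$ and $\pi_{i+1}Q_i$ contain circles.
\end{proof}

A \emph{word} is a product $\alpha=\iota_{i_1}\cdots\iota_{i_r}$ with $m$ endpoints on the left and two on the right, in which a letter $\iota_i$ with $k$ left endpoints satisfies $i\leq k-2$. Its \emph{charge} is the number of odd indices. Put $\alpha^*=\pi_{i_r+1}\cdots\pi_{i_1+1}$, so that $\alpha^*\alpha=1$. A state is \emph{good} if its tangle is $\alpha\beta^*$ for two words $\alpha$ and $\beta$.

\begin{lemma}\label{words} Let $\alpha$ and $\alpha'$ be words.
\begin{enumerate}
\item There is a collar $C$, a state $e$ with tangle $\alpha\alpha^*$, and a morphism $e\to1$ which becomes invertible in $\cU(C\alpha)$ and in $\cU(\alpha^*C)$.
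\item If the charges are equal, then $\alpha=T\alpha'$ for some state $T$ of some collar.
\item If the charges differ, then $\alpha^*T\alpha'$ is null for every state $T$ of every collar.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Write $\alpha=\iota_i\alpha_1$, take $C'$ and $e'\to1$ for $\alpha_1$ by induction, and apply Lemma \ref{nest}. The composite $\iota_ie'\pi_{i+1}\to\iota_i1\pi_{i+1}\to1$ has the required properties.

(2) The relation ``$\alpha=T\alpha'$ for some $T$'' is transitive, and by Lemma \ref{nest} it is preserved when a letter is prefixed to both words. The identities $P_i\iota_{i+2}=\iota_i$ and $Q_{i+1}\iota_i=\iota_{i+2}$ therefore let us change any index by $\pm2$ within its range. Together with $\iota_1\iota_2=\iota_4\iota_1$, this lets us exchange the parities of adjacent indices.

(3) The letter $\iota_i$ raises the Euler characteristic of the black region by one if $i$ is odd, and preserves it if $i$ is even. So $\alpha^*T\alpha'$ differs from $\alpha^*\alpha=1$. Every other tangle with two endpoints on each side is null.
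\end{proof}

A half turn gives the analogues of (2) and (3) on the right, for the tangles $\beta^*$.

\begin{lemma}\label{generate}
There is a collar $\Omega_0$ on $m$ strands in which $1$ is an iterated cone of good states.
\end{lemma}

\begin{proof}
We first find a collar $C$ in which $1$ is an iterated cone of states with tangles $\alpha T$, where $\alpha$ is a word and $T$ is arbitrary. There is nothing to do for $m=2$. Given such a collar $C'$ on $m-2$ strands, let $C_1$ and $C_2$ come from Lemma \ref{nest} with $i=1,2$, and put $C=C_1C_2\sigma_1$. The last crossing exhibits $1$ as a cone of $\iota_1\pi_2$ and $\iota_2\pi_1$. By Lemma \ref{nest}, these are isomorphic to the states $1$ of the faces $\iota_1C'\pi_2$ and $\iota_2C'\pi_1$, and the inductive hypothesis applies.

Let $\Omega_0$ be the product of $C$ and its half turn. Then $1$ is an iterated cone of states $\alpha T\beta^*$, where $T$ has two endpoints on each side. Each of these is null or good.
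\end{proof}

The next lemma controls the maps in these cones.

\begin{lemma}\label{lift}
Let $x$ be a good state of $\Delta$, with tangle $\alpha\beta^*$. Let $\Delta'$ be a face of $\Delta$, let $Z\in\cU(\Delta')$, and let $f:x\to Z$ be a morphism in $\cU(\Delta)$. After an enlargement, the following hold.
\begin{enumerate}
\item Any state of the original $\Delta$ with tangle $\alpha\beta^*$ is isomorphic to $x$.
\item If $x$ is a state of $\Delta'$, then $f$ comes from $\cU(\Delta')$.
\item If every state of the original $\alpha^*\Delta'\beta$ is null, then $f=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Enlarge by the collars of Lemma \ref{words}(1), using $\alpha$ on the left and $\beta$ on the right. Multiplication by the two states $e$ is a functor $E$ from $\cU(\Delta)$ to the enlarged category. It comes with a natural map $\epsilon:E(Z)\to Z$ which is invertible for $Z=x$. Hence
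\[ f=\epsilon_Z\circ E(f)\circ\epsilon_x^{-1}. \]
All of this is compatible with faces, and $E$ factors through $\cU(\alpha^*\Delta\beta)$.

By Proposition \ref{disk}, the latter category is $\Perf(\Z)$, with generator the image of any state with tangle $\alpha\beta^*$. This proves (1). In case (2), the same proposition shows that $\cU(\alpha^*\Delta'\beta)\to\cU(\alpha^*\Delta\beta)$ is an equivalence, so all three factors of $f$ lift. In case (3), $E(Z)=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{split}]
The \emph{type} of a good state $\alpha\beta^*$ is the pair of charges of $\alpha$ and $\beta$. Choose one state $x_c$ of $\Omega_0$ of each type $c$ that occurs. In any enlargement $C\Omega_0C'$, the face $\Omega_c=Cx_cC'$ is pinched. Call an object \emph{split} if, after an enlargement, it is isomorphic to $\bigoplus_cZ_c$ with $Z_c\in\cU(\Omega_c)$.

By Lemma \ref{generate}, the state $1$ is obtained from $0$ by repeatedly taking cones of morphisms $f:x\to Z$ with $x$ good. So it is enough to show that such a cone is split whenever $Z=\bigoplus Z_c$ is. Let $x$ have type $b$. By Lemmas \ref{words}(3) and \ref{lift}(3), we can enlarge so that the components $f_c$ vanish for $c\neq b$. By Lemmas \ref{words}(2) and \ref{lift}(1), we can enlarge again and replace $x$ by an isomorphic state of $\Omega_b$ with the same tangle. By Lemma \ref{lift}(2), after one more enlargement $f_b$ comes from $\cU(\Omega_b)$, and then so does its cone.
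\end{proof}

\section{Uniqueness}

Fix $g\geq2$. A \emph{marked manifold} is a closed oriented $3$-manifold $Y$ with an embedding of $\Sigma_g\times[-1,1]$ whose exterior is connected. Knots in $Y$ will always lie in this exterior. We say that $Y$ \emph{compresses} if a nonseparating curve on $\Sigma_g\times\{\pm1\}$ bounds a disk in the exterior.

\begin{definition}
A \emph{surgery theory} over a principal ideal domain $\Lambda$ assigns to each marked manifold $Y$ a nonempty set of \emph{decorations} $\omega$ and finitely generated modules $G(Y,\omega)$, invariantly under diffeomorphisms of marked manifolds, subject to four axioms.
\begin{enumerate}
\item[(S1)] For every $(Y,\omega)$ and every framed link $L$, there is an exact functor from $\cP^{\otimes L}$ to $\Z/2$-graded complexes of finite free $\Lambda$-modules. Its value on a state $s$ has homology $G(Y_s,\omega_s)$, where $Y_s$ is the surgery with coefficients $s$ and $\omega_s$ is some decoration. For $s=(\infty,\dots,\infty)$ we have $\omega_s=\omega$.
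\item[(S2)] If $Y$ compresses, then $G(Y,\omega)=0$.
\item[(S3)] The module $A=G(S^1\times\Sigma_g,\omega)$ is independent of $\omega$ up to isomorphism.
\item[(S4)] Let $K$ be a framed knot whose trace cobordism $Y\to Y_0$ contains a closed connected oriented surface $S$ with $S\cdot S>2g(S)$. Then for each $\omega$ there are decorations with $G(Y_1,\omega_1)\cong G(Y_0,\omega_0)\oplus G(Y,\omega)$.
\end{enumerate}
\end{definition}

Concretely, (S1) asks for a commutative cube of complexes whose iterated cones compute the surgeries on $L$.

\begin{lemma}\label{reglue}
If $Y'$ is obtained by cutting $Y$ along $\Sigma_g\times\{\pm1\}$ and regluing, then $G(Y,\omega)\cong G(Y',\omega')$ for some $\omega'$. In particular, $G(Y,\omega)\cong A$ if $\Sigma_g$ is a fiber.
\end{lemma}

\begin{proof}
Push a nonseparating curve off $\Sigma_g\times\{\pm1\}$, with its surface framing. The $0$-surgery compresses, and the $\pm1$-surgeries change the gluing by a Dehn twist or its inverse. These twists generate the mapping class group, so (S1) and (S2) give the result.
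\end{proof}

A \emph{balanced sutured manifold} is a compact connected oriented $M$ with nonempty boundary, together with a $1$-manifold $\gamma$ which meets every boundary component and divides $\partial M$ into surfaces $R_\pm$ of equal Euler characteristic. To form a \emph{closure} \cite{KM2}, take a connected oriented surface $T$ with $\partial T=\gamma$, attach $T\times[-1,1]$ along $\gamma$, and identify the two boundary components $R_\pm\cup T$. The result is a marked manifold, and any two closures of the same genus differ by regluing.

A \emph{product disk} is a properly embedded disk meeting $\gamma$ twice. If $M'$ is obtained by cutting $M$ along a nonseparating product disk, then every closure of $M$ is a closure of $M'$, with a band added to $T$.

Let $t\subset M$ be an arc with endpoints on $\gamma$, and let $N$ be its exterior. Cut $\gamma$ at the ends of $t$ and reconnect it by two strands along the new tube, respecting $R_\pm$. This gives balanced sutures $\gamma_n$ on $N$, for $n\in\Z$, which differ by Dehn twists about the meridian of the tube. Suppose that $a\subset T$ is an arc with $\partial a=\partial t$ and $T\setminus a$ connected, and let $K=t\cup a$.

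\begin{lemma}\label{drill}
The integer surgeries on $K$ are closures of the manifolds $(N,\gamma_n)$, with consecutive framings corresponding to consecutive $n$.
\end{lemma}

\begin{proof}
Form a closure of $(N,\gamma_0)$ using $T\setminus a$, and push the meridian of the tube into the interior. Surgery with coefficient $1/n$ twists the sutures $n$ times. After $0$-surgery the meridian bounds a product disk, and cutting along this disk gives $(M,\gamma)$. So, for a suitable gluing, the $0$-surgery is the given closure of $M$, and its dual knot is $K$.
\end{proof}

\begin{lemma}[cf.\ \cite{BS}]\label{bypass}
Let $\eta\subset\partial M$ run across three parallel strands of $\gamma$, from the first to the third, and let $t$ be a push-off of $\eta$. For a suitable framing of $K$, the $\infty$, $0$ and $1$ surgeries are closures of $M$ with these strands replaced by the three smoothings of a crossing.
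\end{lemma}

\begin{proof}
The disk between $t$ and $\eta$ meets the middle strand once. After reindexing, it meets the strands of $\gamma_n$ on the tube $|2n+1|$ times. So it is a product disk for $n=-1,0$. Cutting along it returns $M$, with new sutures near $\eta$ which join the ends of the middle strand to ends of the outer strands. Both results are invariant under a half turn, and they are mirror images of each other. They are therefore the two other smoothings.
\end{proof}

This construction depends only on an oriented neighborhood of $\eta$, so it orders the smoothings by a fixed sense of rotation. That is the sense used in Section 2.

\begin{proposition}\label{handlebody}
For each balanced sutured handlebody $(H,\gamma)$ there are a finitely generated abelian group $V$ and a number $g_0$ such that $G(Y,\omega)\cong V*A$ for every surgery theory of genus $g\geq g_0$ and every decorated closure $(Y,\omega)$.
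\end{proposition}

\begin{proof}
First let $H$ be a ball. If $\gamma$ is connected, then the closure is fibered and $G\cong A$. Otherwise, an innermost component of $\gamma$ bounds a disk in $R_+$, say. The adjacent component of $R_-$ has another boundary circle, so this curve is nonseparating in $R_-\cup T$. The closure compresses, and $G=0$.

In general, choose disks $D_1,\dots,D_r$ which cut $H$ into a ball, each meeting $\gamma$. Remove a small gap from a neighborhood of $\partial D_i$ to obtain a rectangle which $\gamma$ crosses in parallel strands. Replace these strands by the diagram $\Omega^i$ of Proposition \ref{split}. We obtain a diagram $\Delta$ on $\partial H$ having $\gamma$ as a state.

If $g$ is large, then $T$ contains disjoint arcs $a$, one for each crossing, with the required endpoints and with connected complement. Lemma \ref{bypass} gives a framed link $L\subset Y$ such that $Y_s$ is a closure of $H$ with the sutures given by the state $s$. Let $\Psi$ be the functor provided by (S1).

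We claim that $Y_s$ compresses if $s$ is null in some rectangle. If there is a circle in the rectangle, take an innermost one. It is not the only suture, since $H$ is balanced and has positive genus, so the argument for the ball applies. If no strand crosses the rectangle, then $\partial D_i$ is isotopic to a curve in $R_+$ or $R_-$. This curve is nonseparating in $\partial H$ and the sutures are nonempty, so each piece of its complement in $R_\pm$ meets a suture. It is therefore nonseparating in $R_\pm\cup T$.

Thus $\Psi$ factors through $\bigotimes_i\cU(\Omega^i)$. By Proposition \ref{split}, $\Psi(\gamma)\cong\bigoplus_j\Psi(Z_j)$, where each $Z_j$ is an object of $\cP^{\otimes L_j}$, and $L_j$ is the set of crossings of a face $\Delta_j$ which is pinched in every rectangle. The faces and objects do not depend on $G$, $Y$ or $\omega$.

Compress $\partial H$ along the pinching curves. This turns $\Delta_j$ into a diagram on a sphere, and for each state of $\Delta_j$ it cuts $H$ along product disks into a ball. Removing a point from an edge gives a diagram $\widehat\Delta_j$ in a disk with two endpoints. By the case of the ball, $\Psi$ kills its null states, and has homology $A$ on every other state $x$. If all states are null then $\Psi(Z_j)=0$. Otherwise Proposition \ref{disk} gives $Z_j\cong V_j\otimes x$ in $\cU(\widehat\Delta_j)$, for some $V_j\in\Perf(\Z)$, and so $\Psi(Z_j)\cong V_j\otimes\Psi(x)$. Take $V=\bigoplus_jH_*(V_j)$.
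\end{proof}

To pass to general manifolds we allow formal differences of finitely generated abelian groups. This is harmless, since direct sum is cancellative for finitely generated modules over $\Lambda$.

\begin{proposition}\label{general}
Proposition \ref{handlebody} holds for every balanced $M$ with $H_2(M)=0$, with $V$ a formal difference.
\end{proposition}

\begin{proof}
The boundary of $M$ is connected, so $M$ becomes a handlebody when finitely many arcs are removed. We induct on their number. Let $t$ be one of them, with its endpoints moved to $\gamma$. Its exterior $N$ has $H_2(N)=0$, so the result holds for each $(N,\gamma_n)$.

Fix a surface $T$ of genus at least two containing an arc $a$ as in Lemma \ref{drill}. By Mayer--Vietoris, $X=M\cup(T\times[-1,1])$ has $b_2=1$. Its closure $Y$ has $b_1=1$ exactly when two Lagrangians in $H_1(\partial X;\Q)$ are transverse, namely the graph determined by the gluing and the kernel of the map to $H_1(X;\Q)$. Graphs of symplectic maps form a dense open subset of the Lagrangian Grassmannian, and the integral symplectic group is Zariski dense. So we can choose the gluing with $b_1(Y)=1$. We also make it the identity near a point of $T\setminus a$, which gives a circle $\ell$ meeting the marking surface once.

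The knot $K=t\cup a$ misses the marking surface, so it has finite order $d$ in homology. Since the meridian of $\ell$ is null-homologous in $Y\setminus\ell$, the link $J$ of $d$ parallel copies of $K$, in a fixed framing, bounds a connected surface $F\subset Y\setminus\ell$. Raise the framing by $n$. The link of $d$ parallel copies in the new framing is obtained from $J$ by $nd(d-1)$ oriented band moves, and it bounds $d$ copies of the core of the $2$-handle. We obtain a closed surface $S$ in the trace with
\[ \chi(S)=\chi(F)+d-nd(d-1),\qquad S\cdot S=nd^2+\text{constant}. \]
Hence $S\cdot S>2g(S)$ for some large $n$, which we now fix.

Replacing a neighborhood $D^2\times S^1$ of $\ell$ by $(\Sigma_h\setminus D^2)\times S^1$ produces closures of every larger genus, without affecting $K$ or $S$. For these closures, (S4) and Lemma \ref{drill} give the result with $V$ the difference of the classes of two consecutive manifolds $(N,\gamma_n)$. Lemma \ref{reglue} extends it to all closures.
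\end{proof}

\section{Monopoles}

For a marked manifold $Y$, let $HM(Y|\Sigma_g)$ be the sum of the integral monopole Floer groups over the $\mathrm{spin}^c$ structures with $\langle c_1,\Sigma_g\rangle=2g-2$. Its value on a closure of $M$ is $SHM(M;\Z)$, by definition \cite{KM2}. As decorations we allow the rank one local systems of \cite{QY}, including the trivial one.

These groups form a surgery theory with $A=\Z$. Axiom (S1) is the link surgery theorem of Qiu and Ye \cite{QY}, whose maps preserve $\langle c_1,\Sigma_g\rangle$; see also \cite[Remark 1.2]{TY}. Axiom (S2) is the adjunction inequality in dimension three \cite{KM1}. Axiom (S3) holds because the equations on $S^1\times\Sigma_g$ have a single nondegenerate solution in these $\mathrm{spin}^c$ structures \cite[Section 2]{KM2}. For (S4), the blow-up formula and the adjunction inequality in dimension four show that the trace map vanishes, in each $\mathrm{spin}^c$ structure and with any coefficients. We then use the following remark, which we will need again.

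\begin{quote}
$(\dagger)$ The ungraded homology of a finite free complex $C$ over the $p$-adic integers $\Z_p$ is determined by the lengths of $H_*(C\otimes\Z/p^j)$ for $j\geq1$. Indeed, a summand $\Z_p$ contributes $j$, and a summand $\Z/p^a$ contributes $2\min(a,j)$.
\end{quote}

\begin{proof}[Proof of Theorem \ref{unique}]
Applying Proposition \ref{general} to this theory gives $V=SHM(M;\Z)$.
\end{proof}

Let $Y$ be a rational homology sphere, and let $Y(1)$ be the complement of a ball, with one suture. Then $H_2(Y(1))=0$, and $Y\#(S^1\times\Sigma_g)$ is a closure of $Y(1)$. We recall why
\begin{equation}\label{hat}
SHM(Y(1);\Z)\cong\HFhat(Y;\Z);
\end{equation}
compare \cite{Le}. By Kutluhan, Lee and Taubes \cite{KLT}, we may compute with $HF^+$ in place of $HM$. Just one relevant $\mathrm{spin}^c$ structure on $S^1\times\Sigma_g$ contributes, and it has $HF^+\cong\Z$. Since $\Z[[U]]$ has global dimension two, the completed complex $CF^-$ is equivalent to the cone of $U$ on $\Z[[U]]$. The connected sum formula \cite{OS} now gives \eqref{hat}.

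\section{Instantons}

Fix an odd prime $p$. Coefficients are in $\Z_p$ unless stated otherwise. We use the following properties of $\Is$ from \cite{Sc}, which builds on \cite{KM5}.

\begin{enumerate}
\item[(I1)] Cobordisms with bundles induce maps, functorially up to sign. The map is zero if the cobordism contains a sphere of square $-1$ on which the bundle is odd. The complex of a connected sum is equivalent to the tensor product of the complexes, naturally for cobordisms of the summands.
\item[(I2)] For a framed knot $K$ and a cycle $\omega$ in its exterior, the $2$-handle cobordisms induce an exact triangle
\[ \Is(Y,\omega+K)\to\Is(Y_0,\omega)\to\Is(Y_1,\omega)\to\Is(Y,\omega+K). \]
The bundles on the cobordisms are dual to $\omega\times[0,1]$ plus fixed surfaces.
\item[(I3)] For a framed link $L$ there is a complex filtered by $\{0,1\}^L$. The subquotient belonging to a state $s$, in which the coordinates with $s(i)=\infty$ are left free, computes $\Is(Y_s,\omega_s)$. Here $\omega_s$ agrees with $\omega$ away from $L$. A cobordism made of $2$-handles attached away from $L$ induces a filtered chain map, which gives the usual cobordism map for each $s$.
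\end{enumerate}

The last sentence is the link surgery construction of \cite{Sc} applied to the union of $L$ and the attaching circles.

\begin{proposition}\label{adjunction}
If a cobordism $W$ contains a closed connected oriented surface $S$ with $S\cdot S\geq\max(2g(S)-1,1)$, then $W$ induces zero on $\Is(\,\cdot\,;\Z/p^j)$, for every bundle and every $j$.
\end{proposition}

\begin{proof}
Let $B_1\subset\#^2S^1\times S^2$ be one component of the Borromean rings, after $0$-surgery on the other two. Let $B_k\subset Z_k=\#^{2k}S^1\times S^2$ be the connected sum of $k$ copies of $B_1$. Its $n$-surgery $Y_{k,n}$ is a circle bundle over $\Sigma_k$. Consider the triangle
\[ \Is(Y_{k,n+1})\xrightarrow{\ h_{k,n+1}\ }\Is(Z_k)\xrightarrow{\ f_{k,n}\ }\Is(Y_{k,n})\longrightarrow\Is(Y_{k,n+1}). \]
Each of the first two cobordisms carries two bundles which are trivial on $Z_k$. They are distinguished by their parity on the capped Seifert surface, and they arise in (I2) by taking $\omega$ to be empty or a meridian. The module $\Is(Z_k)$ is free of rank $4^k$.

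Start with $k=1$. The manifold $Y_{1,1}$ is $(0,0,1)$-surgery on the Borromean rings. Two triangles express it in terms of $S^1\times S^2$, $S^3$ and the Poincar\'e sphere. The last of these has one-dimensional $\Is$ over $\F_p$, because $p$ is odd \cite{Sc,LY3}. So $\dim\Is(Y_{1,1};\F_p)\leq4$. On the other hand, $\dim\Is(Y_{1,3};\CC)=12$ by the computation for circle bundles in \cite{LY2}. On both manifolds the meridian is zero mod $2$, so these statements apply to both choices of $\omega$. Each step in $n$ raises the dimension by at most $4$. Hence the dimensions for $n=1,2,3$ are $4,8,12$, over both $\F_p$ and $\Q$. The groups are therefore free over $\Z_p$, and $h_{1,2}$ and $h_{1,3}$ are surjective for both bundles.

Now let $2k\leq n+1\leq3k$, and write $n+1$ as a sum of $k$ terms equal to $2$ or $3$. Use these terms to frame a split union of $k$ copies of $B_1$ in $Z_k$. By (I1), the reversed trace of this link induces a surjection onto $\Is(Z_k)$, for any choice of parities. Sliding one component over the others turns it into $B_k$ with framing $n+1$, so this surjection factors through $h_{k,n+1}$. Thus $f_{k,n}=0$ for both bundles. As $\Is(Z_k)$ is free, the chain map $f_{k,n}$ is null-homotopic.

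Finally, put $n=S\cdot S$, and add trivial handles to $S$ until its genus is $k=\lfloor(n+1)/2\rfloor$. Join a neighborhood of $S$ to the incoming end $Y$ by a tube. This shows that $W$ begins with $2k$ one-handles, followed by the trace of $n$-surgery on $B_k\subset Y\#Z_k$. So its map factors through $\mathrm{id}\otimes f_{k,n}$.
\end{proof}

We next construct the operator which replaces the eigenspace decomposition. The elliptic surface $X=E(g+1)$ is a double cover of $\mathbb{CP}^1\times\mathbb{CP}^1$. It has a genus $g$ Lefschetz fibration with a section, whose fiber $\Sigma$ meets the elliptic fiber twice, and whose vanishing cycles are
\[ (c_1\cdots c_{2g}\,c_{2g+1}\,c_{2g+1}\,c_{2g}\cdots c_1)^4 \]
for the standard chain of curves $c_i$ \cite{GS}. Two adjacent copies of $c_{2g+1}$ give a sphere $e$ of square $-2$. Both $e$ and $\Sigma$ are nonzero mod $2$, so we can choose $w\in H^2(X;\Z)$ which is odd on both.

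A decoration of a marked manifold $Y$ will be a mod $2$ cycle $\omega$ which meets $\Sigma_g\times[-1,1]$ in a fixed vertical arc. Take a fiber sum of $Y\times[0,1]$ with $(X,w)$ inside $\Sigma_g\times[-1,1]\times[0,1]$. The result is a cobordism from $(Y,\omega)$ to itself. It consists of $2$-handles attached along the vanishing cycles, with framing $-1$ relative to the surface.

Choose nonseparating curves $a_1,\dots,a_q$ whose twists generate the mapping class group. For each $i$, form this cobordism using an identification of $\Sigma$ with $\Sigma_g$ that takes $c_{2g+1}$ to $a_i$. Let $\Phi$ be the composite of the $q$ induced maps. All choices are made once, independently of $Y$. The powers $\Phi^{n!}$ converge $p$-adically to an idempotent, whose image is the summand on which $\Phi$ is invertible. Define
\[ G(Y,\omega)\subset\Is(Y,\omega;\Z_p) \]
to be this summand.

\begin{proposition}\label{theory}
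$G$ is a surgery theory over $\Z_p$.
\end{proposition}

\begin{proof}
For (S1), take the complex of (I3). Its subcomplexes indexed by $\{1,\infty\}^L$ form a commutative cube of inclusions, whose iterated cones are the remaining subquotients. The operator $\Phi$ is realized by a filtered chain map, so $\lim\Phi^{n!}$ is an idempotent endomorphism of this cube. Its image is the required cube.

For (S2), suppose first that some $a_i$ bounds a disk. Consider the two handles along $a_i$ which make up the sphere $e$. The disk caps off their cores to give two spheres of square $-1$, whose classes differ by $e$. The bundle is odd on one of them, so $\Phi=0$ by (I1). This case of (S2) is all that the proof of Lemma \ref{reglue} needs, since the twists along the $a_i$ generate. Any compressing curve can be moved to $a_1$ by regluing, so the general case follows.

For (S3), let $c$ be a nonseparating curve in a fiber outside the marking. There is a mapping torus $Y$ of a Dehn twist, with $K$ a surface-framed copy of $c$, such that $Y_0$ compresses and $Y_1=S^1\times\Sigma_g$. Then $G(Y_1,\omega)\cong G(Y,\omega+K)$. The meridian of $K$ bounds a disk in $Y$ and is homologous to $c$ in $Y_1$. Adding it to $\omega$ gives $G(Y_1,\omega+c)\cong G(Y_1,\omega)$. Up to homology in the exterior, any two decorations differ by a sum of such curves.

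For (S4), Proposition \ref{adjunction} shows that the length of $\Is(Y_1;\Z/p^j)$ is the sum of the lengths for $Y_0$ and $Y$. The triangle splits into the part on which $\Phi$ is invertible and its complement. Lengths are subadditive in each part, hence additive in each. Now apply $(\dagger)$.
\end{proof}

It remains to see that the localization has not destroyed everything.

\begin{proposition}\label{nonzero}
The coefficient module of $G$ has positive rank.
\end{proposition}

\begin{proof}
Let $Z=S^1\times\Sigma_g$, with $\omega=S^1\times\mathrm{pt}$. Since $\Phi$ is defined over $\Z$ and $p$ is odd, it suffices to show that some power of $\Phi$ has an eigenvalue $\pm2^N$ on $\Is(Z,\omega;\CC)$.

We use the unframed groups of \cite[Section 7]{KM2}, over $\CC$. Write $I(\,\cdot\,|\Sigma)$ for the generalized eigenspace of $(\mu(\Sigma),\mu(\mathrm{pt}))$ with eigenvalues $(2g-2,2)$. The space $I(Z|\Sigma)$ is one-dimensional, so each factor of $\Phi$ acts on it by a scalar $\lambda$.

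We compute $\lambda$ from closed manifolds. For a $4$-manifold of simple type containing $\Sigma$, let $\tau$ be the sum of the coefficients, in its Donaldson series, of the basic classes $\kappa$ with $\kappa\cdot\Sigma=2g-2$. If the manifold is split along $Z$, then $\tau$ is a fixed nonzero multiple of the pairing of the projections to $I(Z|\Sigma)$ of the two relative invariants. Hence
\[ \tau(X\#_\Sigma X\#_\Sigma X)=\pm\lambda\,\tau(X\#_\Sigma X). \]
Mu\~noz's gluing theorem \cite{Mu1,Mu2} applies to manifolds of simple type with $b_1=0$ and $b^+>1$, with bundles odd on $\Sigma$. It says that their fiber sum is again such a manifold, and it gives
\[ \tau(X_1\#_\Sigma X_2)=\pm2^{7g-9}\,\tau(X_1)\,\tau(X_2). \]
The Donaldson series of $E(g+1)$ is $e^{Q/2}\sinh^{g-1}(F)$, where $F$ is the elliptic fiber, and a change of bundle only changes the signs of the coefficients \cite{KM4}. Thus $\tau(X)=\pm2^{1-g}$, and
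\[ \lambda=\pm2^{6g-8}. \]

Now consider $I(Z\#T^3|\Sigma)$. This space is nonzero. Indeed, by \cite[Section 2.3]{KM3} it is the sutured instanton homology of the twice-punctured $3$-sphere, which is $\Is(S^1\times S^2;\CC)=\CC^2$. Excision along $\Sigma$ \cite[Theorem 7.7]{KM2} gives an isomorphism
\[ I(Z\#T^3|\Sigma)\otimes I(Z|\Sigma)\longrightarrow I(Z\#T^3|\Sigma). \]
A fiber sum performed near the second incoming end of the excision cobordism can be moved to the outgoing end. Therefore $\Phi$ acts on $I(Z\#T^3|\Sigma)$ by $\pm2^{q(6g-8)}$. Finally, $\Is(Z,\omega)$ consists of four consecutive gradings of the $\Z/8$-graded group $I(Z\#T^3)$, and a degree four involution, commuting with $\Phi$ up to sign, identifies it with the other four. So $\Phi^8$ has the required eigenvalue on $\Is(Z,\omega;\CC)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $g$ large, and evaluate $G$ on the closure $Y\#(S^1\times\Sigma_g)$ of $Y(1)$, decorated by $\omega+(S^1\times\mathrm{pt})$. By (I1), $\Phi$ acts on the second tensor factor, so the value is $\Is(Y,\omega;\Z)*A$. Theorem \ref{unique} and \eqref{hat} then give
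\[ \Is(Y,\omega;\Z)*A\;\cong\;\HFhat(Y;\Z)*A. \]

We claim that $V*A$ determines $V\otimes\Z_p$. It determines the rank of $V$, because $A$ has positive rank. Write $m_a$ for the number of summands $\Z/p^a$ in a module. Then $m_a(V*A)$ equals
\[ m_a(V)\Big(\operatorname{rank}A+2\sum_{b\geq a}m_b(A)\Big) \]
plus terms depending only on $A$, the rank of $V$, and the numbers $m_b(V)$ with $b>a$. The factor in parentheses is positive, so descending induction on $a$ proves the claim.

Hence the finitely generated groups $\Is(Y,\omega;\Z)$ and $\HFhat(Y;\Z)$ have the same rank, and the same $p$-primary torsion for every odd $p$.
\end{proof}

\end{document}
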